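# Vojta's conjecture on blowups of projective space, the abc conjecture, and algebraic points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yasufuku showed that the $abc$ conjecture implies Vojta's Main Conjecture on certain blowups of $\mathbb P^2$, and that the latter implies a special case of $abc$. We determine the exact Diophantine content of the conjecture on each of these surfaces, and deduce that on an explicit sequence of them it is equivalent to the full $abc$ conjecture. We then prove a converse in every dimension. The inequality $h_K\le\varepsilon h_A+O(1)$ for $\mathbb Q$-points on blowups of projective spaces implies Vojta's general conjecture, with truncated counting function and discriminant term, for points of bounded degree on all varieties over all number fields.

## 1. Introduction

### 1.1. The conjectures

Heights are absolute and logarithmic. Let $X$ be a smooth projective variety over a number field $k$, let $D$ be a simple normal crossings (snc) divisor, and let $A$ be ample. Let $P\notin D$ be a closed point with residue field $L$. For a finite place $v$ of $L$, put $q_v=\log(\mathrm Nv)/[L:\mathbb Q]$, and let $n_v(D,P)\ge0$ be the intersection multiplicity of $P$ and $D$ at $v$ in a fixed integral model. For a finite set $S$ of places of $k$ containing the archimedean ones, put
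$$N_S(D,P)=\sum_{v\nmid S}n_v(D,P)q_v,\qquad N^{(1)}(D,P)=\sum_{n_v(D,P)>0}q_v,\qquad \Delta(P)=\frac{\log|\operatorname{disc}L|}{[L:\mathbb Q]}.$$

Each statement below asserts an inequality for every $\varepsilon>0$ and all $P$ outside a proper closed subset. The subset and the $O(1)$ may depend on all the data except $P$.

- **(Can)** $h_{K_X}(P)\le\varepsilon h_A(P)+O(1)$ for $P\in X(k)$.
- **(Main)** For every $S$: $\ h_{K_X+D}(P)\le N_S(D,P)+\varepsilon h_A(P)+O(1)$ for $P\in X(k)$.
- **(Trunc)** $h_{K_X+D}(P)\le N^{(1)}(D,P)+\varepsilon h_A(P)+O(1)$ for $P\in X(k)$.
- **(Gen)** For every $d$: $\ h_{K_X+D}(P)\le N^{(1)}(D,P)+\Delta(P)+\varepsilon h_A(P)+O(1)$ for $P$ of degree at most $d$.

By Kodaira's lemma one may equivalently take $A$ big. (Main) is Vojta's Main Conjecture [V87], and (Can) is its case $D=0$. (Gen) is his general $abc$ conjecture [V98]; see [L] for the role of the degree bound. Clearly (Gen) $\Rightarrow$ (Trunc) $\Rightarrow$ (Main). The *$abc$ conjecture over $k$* is (Trunc) for $(\mathbb P^1,[0]+[1]+[\infty])$.

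Let $x,y$ be affine coordinates on $\mathbb P^2$. Let $L_1,L_2,L_3$ be the lines $y=0$, $x=0$ and the line at infinity. Blow up distinct points $p_i=(a_i,0)$, where $a_1,\dots,a_\ell\in k^*$. Then perform any finite sequence of blowups at intersection points of components of the preimage of $L_1$. Let $Y$ be the resulting surface and $D$ the reduced preimage of $L_1+L_2+L_3$. We call $(Y,D)$ a *Yasufuku pair*.

### 1.2. Previous results

Yasufuku [Y] proved the following.

- (Main) holds for $(Y,D)$ if every centre lies on the strict transform $\widetilde L_1$.
- The $abc$ conjecture implies (Main) for all Yasufuku pairs.
- If $\ell=1$ and some centre is off $\widetilde L_1$, then (Main) implies $abc$ for triples $(x,1-x,1)$ with $x$ an $S$-unit. For $S$-integers $x$ with $N_S([0],x)\le\rho h(x)+O(1)$ he obtains $N^{(1)}([1],x)\ge(1-3\rho-\varepsilon)h(x)-O(1)$, but for $\rho>0$ only if certain auxiliary points avoid the exceptional set.

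Vojta [V00] deduced the full $abc$ conjecture from (Main), using varieties whose dimension tends to infinity as $\varepsilon\to0$. In fixed dimension he obtained $abc$ with exponent $27+\varepsilon$ from (Can) on a threefold, and an $abc$-like statement from a rational surface.

In [V98] he showed that (Gen) follows from its untruncated version for algebraic points of bounded degree. See [AV] and [Gr] for versions involving stacks. These reductions start from a conjecture on algebraic points that already contains the discriminant term.

To my knowledge it was not known that (Main) in any bounded dimension implies $abc$, or that (Main) implies (Trunc) or (Gen).

### 1.3. New results

For an exceptional curve $E\subset Y$ over $p_i$, put $b_E=\operatorname{ord}_E(x-a_i)$. For $n\ge0$ define
$$\nu_i(n)=\min\{s+t:\ sb_E+tb_{E'}=n,\ \ s,t\in\mathbb Z_{\ge0}\},$$
where $E,E'$ range over exceptional curves over $p_i$ that meet or coincide. Then $\nu_i(0)=0$, and $1\le\nu_i(n)\le n$ for $n\ge1$. For $x\in k$ write $n_{i,v}=\max(0,\operatorname{ord}_v(x-a_i))$.

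**Theorem 1.** *(Main) holds for a Yasufuku pair over $k$ if and only if, for every $S$ and every $\varepsilon>0$,*
$$\ell\,h(x)\le N_S([0]+[\infty],x)+\sum_{i=1}^{\ell}\sum_{v\notin S}\nu_i(n_{i,v})q_v+\varepsilon h(x)+O(1)\tag{1}$$
*for all $x\in k\setminus\{0,a_1,\dots,a_\ell\}$.*

For $R\ge4$ define a Yasufuku pair $(Y_R,D_R)$ as follows. Take $\ell=3$ and blow up $R+1$ times over each $p_i$. The first centre is $p_i$, with exceptional curve $E_1$. The second is $E_1\cap\widetilde L_1$. Each later centre is the intersection of the newest exceptional curve with the strict transform of $E_1$.

**Corollary 2.** *Fix a number field $k$.*

1. *(Main) for $(Y_R,D_R)$ implies, for all $x\in k\setminus\{0,1\}$,*
$$h(x)\le\Big(\frac{R-1}{R-3}+\varepsilon\Big)N^{(1)}([0]+[1]+[\infty],x)+O(1).$$
2. *The $abc$ conjecture over $k$ is equivalent to (Main) for all $(Y_R,D_R)$, and to (Main) for all Yasufuku pairs over $k$.*
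3. *If $\ell=1$, $a_1=1$ and some centre is off $\widetilde L_1$, then (Main) implies, for all $x\in k\setminus\{0,1\}$,*
$$N^{(1)}([1],x)\ge(1-\varepsilon)h(x)-2N_S([0]+[\infty],x)-O(1).$$

Thus Yasufuku's partial converse becomes an equivalence. Part 3 replaces his $1-3\rho$ by $1-2\rho$ and removes the condition on the exceptional set.

Next we remove the divisor from the hypothesis and allow any dimension.

**Theorem 3.** *Let $X$ be a smooth projective geometrically integral variety over $\mathbb Q$, with an snc divisor $D$. Then (Trunc) for $(X,D)$ over $\mathbb Q$ follows from either of these statements:*

- *(a) (Can) over $\mathbb Q(\sqrt{13},\sqrt{17})$ for all smooth projective varieties birational to $X\times\mathbb P^1$;*
- *(b) (Can) over $\mathbb Q$ for all smooth projective varieties birational to $X\times\mathbb P^2$.*

In particular, the classical $abc$ conjecture follows from (Can) on rational surfaces over one quartic field. It also follows from (Can) on rational threefolds over $\mathbb Q$.

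**Theorem 4.** *The following are equivalent.*

1. *(Can) holds over $\mathbb Q$ for every variety obtained from some $\mathbb P^m_{\mathbb Q}$ by successive blowups along smooth centres.*
2. *(Main) holds for all $(X,D)$ over all number fields.*
3. *(Trunc) holds for all $(X,D)$ over all number fields.*
4. *(Gen) holds for all $(X,D)$ over all number fields.*

In [V00], (Main) is described as "possibly weaker" than the bounded-degree conjecture for curves. Theorem 4 shows that it implies that conjecture, and its analogue in every dimension.

These results are unconditional implications between conjectures. We do not prove the conjectures themselves.

**Sources of ideas.** Encoding high powers of primes in auxiliary coordinates goes back to [V00] and [Y], and translating away from the exceptional set is used in [V00]. Viewing a limit of heights as a movable curve class parallels McQuillan's use of Ahlfors currents [M], and occurs in the theory of globally valued fields [BH]. Proposition 6 below is in the spirit of McQuillan's tautological inequality.

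## 2. Surfaces

### Proof of Theorem 1

Both (Main) and (1) become stronger as $S$ grows. So we may assume that $S$ contains the places over $2$, that $\mathcal O_S$ is principal, and that all $a_i$ and $a_i-a_j$ ($i\ne j$) are $S$-units. Perform the blowups over $\mathcal O_S$.

Put $v(z)=-[k_v:\mathbb Q_v]\log|z|_v/[k:\mathbb Q]$, where $|\cdot|_v$ extends a standard absolute value of $\mathbb Q$, and put $v^+=\max(0,v)$. For finite $v$ we have $v(z)=q_v\operatorname{ord}_vz$.

**Multiplicities.** Near $p_i$, the map $Y\to\mathbb P^2$ is toric in the coordinates $(x-a_i,y)$. Its fan is a regular subdivision of the first quadrant. It contains the ray $(1,1)$, and all other new rays lie between $(1,1)$ and $(0,1)$. Every ray except $(1,0)$ corresponds to a component of $D$. The ray of an exceptional curve $E$ has first coordinate $b_E$.

Let $\varphi_i$ be the function that is linear on each cone, equals $0$ at $(1,0)$, and equals $1$ at the other primitive ray generators. Then
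$$\nu_i(n)=\min_{m\in\mathbb Z,\ m\ge n}\varphi_i(n,m).$$

Let $P=(x,y)$ and $v\notin S$. If $n=\operatorname{ord}_v(x-a_i)$ and $m=\operatorname{ord}_vy$ are both positive, the toric charts give $n_v(D,P)=\varphi_i(n,m)$. If this happens for no $i$, the multiplicity can be computed on $\mathbb P^2$:
$$n_v(D,P)q_v=v(x)+v(y)-3\min(0,v(x),v(y)).\tag{2}$$

**Local comparison.** The first centre over $p_i$ is a smooth point of the boundary, and all later centres are nodes. Hence $K_Y+D$ is linearly equivalent to the sum of the total transforms of the $\ell$ first exceptional curves. Therefore
$$h_{K_Y+D}(P)-N_S(D,P)=\sum_vf_v+O(1),$$
where
$$f_v=\sum_i\min\big(v^+(x-a_i),v^+(y)\big)-\mathbf 1_{v\notin S}\,n_v(D,P)q_v.$$
On the other hand, (1) says that $\sum_vg_v\le\varepsilon h(x)+O(1)$, where
$$g_v=\sum_iv^+(x-a_i)-\mathbf 1_{v\notin S}\Big(|v(x)|+\sum_i\nu_i(n_{i,v})q_v\Big).$$

We claim that $f_v\le g_v$, with equality for a suitable value of $v(y)$.

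- If $v\in S$, the inequality is clear. Equality holds when $v(y)\ge g_v$.
- If $v\notin S$ and all $n_{i,v}$ vanish, (2) gives $f_v\le-|v(x)|=g_v$. Equality holds when $v(y)=\min(0,v(x))$.
- Suppose $v\notin S$ and $n=n_{i,v}>0$. Then $i$ is unique, $v(x)=0$, and $g_v=(n-\nu_i(n))q_v\ge0$. Put $m=\operatorname{ord}_vy$. If $m\le0$, then $f_v\le0$. If $0<m<n$, then $\varphi_i(n,m)=m$ and $f_v=0$. If $m\ge n$, then $f_v=(n-\varphi_i(n,m))q_v\le g_v$, with equality for a minimizing $m$.

In the last case a minimizing $m$ is $O(n)$, because $\nu_i(n)\le n$ and $\varphi_i(n,m)\gg m$ on the cone $m\ge n\ge0$.

Summing $f_v\le g_v$ shows that (1) implies (Main).

**The converse.** Assume (Main), and let $x$ be given. Choose $v_0\in S$ with $g_{v_0}$ minimal, so that $g_{v_0}\le\ell h(x)/|S|+O(1)$.

Since $\mathcal O_S$ is principal, some $y\in k^*$ has the optimal valuation just described at every $v\notin S$. By the $S$-unit theorem we may also arrange $v(y)=g_v+O(1)$ for $v\in S\setminus\{v_0\}$. The product formula then gives $h(y)\le Ch(x)+O(1)$, with $C$ depending only on $Y$. Since $f_{v_0}\ge0$,
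$$\sum_vf_v\ge\sum_vg_v-\frac{\ell}{|S|}h(x)-O(1).\tag{3}$$

Apply (Main) with $A$ the pullback of a line. The exceptional set lies over a plane curve, say of degree $e$. For all but finitely many $x$, one of the points $(x,2^ty)$ with $0\le t\le e$ avoids this curve. Replacing $y$ by $2^ty$ preserves (3) and the bound on $h(y)$. Thus
$$\sum_vg_v\le\Big(\frac{\ell}{|S|}+(1+C)\varepsilon\Big)h(x)+O(1),$$
where the $O(1)$ absorbs the finitely many remaining $x$. Since $S$ may be enlarged at will, (1) follows. ∎

### Proof of Corollary 2

(1) Over each $p_i$, the exceptional curves $E_2,\dots,E_{R+1}$ of $Y_R$ form a chain with $b_E=1,\dots,R$. For $n\ge1$ put $c=\lceil n/R\rceil$. Then $n$ is a sum of $c$ integers, each equal to $\lfloor n/c\rfloor$ or $\lceil n/c\rceil$, and these lie in $[1,R]$. Hence $\nu_i(n)\le c\le(n+R-1)/R$.

We have $N_S([0]+[\infty],x)\le2h(x)+O(1)$ and $\sum_{i,v}n_{i,v}q_v\le3h(x)+O(1)$. So inequality (1) gives
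$$\Big(1-\frac3R-\varepsilon\Big)h(x)\le\Big(1-\frac1R\Big)N^{(1)}([a_1]+[a_2]+[a_3],x)+O(1).$$
Now move $a_1,a_2,a_3$ to $0,1,\infty$ by a Möbius transformation.

(2) Letting $R\to\infty$ gives $abc$. Conversely, $abc$ over $k$ implies (Trunc) for every reduced divisor on $\mathbb P^1_k$, by the Belyi map argument of [E], [vF]. For the divisor $[0]+[\infty]+\sum[a_i]$ this gives inequality (1), because $\nu_i(n)\ge1$ for $n\geq 1$. This direction is Yasufuku's.

(3) The first blowup off $\widetilde L_1$ creates a curve with $b_E=2$ that meets a curve with $b_E=1$. Later blowups do not increase $\varphi_1$. Hence $\nu_1(n)\le(n+1)/2$, and inequality (1) gives
$$h(x)\le N_S([0]+[\infty],x)+\tfrac12h(x)+\tfrac12N^{(1)}([1],x)+\varepsilon h(x)+O(1).\qquad∎$$

## 3. From the canonical inequality to truncation

### 3.1. Norms

From now on $v$ denotes a place of $\mathbb Q$. The symbol $c_v$ denotes a family of nonnegative constants, zero for all but finitely many $v$. It may change from line to line, but never depends on the point considered.

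We metrize a vector bundle on a projective $\mathbb Q$-variety by extending it to a vector bundle on some projective flat model, and choosing a hermitian metric at infinity. This gives norms on the fibres at $\mathbb C_v$-points, ultrametric for finite $v$. Every map of vector bundles has operator norm at most $e^{c_v}$.

Let $s$ be a rational section of a line bundle $M$ that is regular and nonzero at a point $P$ with residue field $L$. Then
$$h_M(P)=-\frac1{[L:\mathbb Q]}\sum_v\sum_{\sigma:L\to\mathbb C_v}\log\|s(P)\|_\sigma+O(1).\tag{4}$$
See [BG, Chapter 2] for this formalism.

Write $\operatorname{dlog}f=\mathrm df/f$. If $W$ is smooth and projective and $f:W\to\mathbb P^1$ is a *morphism*, the bundle map $f^*\Omega_{\mathbb P^1}\to\Omega_W$ gives
$$\|\mathrm df\|_v\le e^{c_v}\max(1,|f|_v)^2,\qquad\log\|\operatorname{dlog}f\|_v\le\big|\log|f|_v\big|+c_v.\tag{5}$$

Let $X$ be a smooth projective integral $\mathbb Q$-scheme of dimension $n\ge1$, with an snc divisor $D$. Let $\lambda_v\ge0$ be Weil functions for $D$, given by the model at finite places. Fix a nonzero rational $n$-form $\omega$. Write $\|\omega\|^{\log}$ for its norm as a section of $K_X+D$.

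**Lemma 5.** *There are finitely many tuples $(x_1,\dots,x_n)$ of nonzero rational functions on $X$, called charts, with the following property. For each chart, $\eta=\operatorname{dlog}x_1\wedge\dots\wedge\operatorname{dlog}x_n$ is nonzero; write $\omega=g\eta$. For every $v$ and every $P\in X(\mathbb C_v)$ outside a fixed proper closed subset, some chart satisfies*
$$\log|g(P)|_v\le\log\|\omega(P)\|_v^{\log}+c_v,\qquad\max_i\big|\log|x_i(P)|_v\big|\le\lambda_v(P)+c_v.$$

*Proof.* At a closed point choose parameters $t_1,\dots,t_n$ such that $D$ is given by $t_1\cdots t_r=0$. Put $x_i=t_i$ for $i\le r$ and $x_i=1+t_i$ for $i>r$. On an affine neighbourhood $U$, the $x_i$ are regular, their product defines $D$, and $\eta$ generates $K_X+D$. Finitely many such $U$ cover $X$.

For all but finitely many $p$, this cover and these properties extend to the model over $\mathbb Z_{(p)}$. A chart containing the reduction of $P$ then works with $c_p=0$. For each remaining $v$, the space $X(\mathbb C_v)$ is a finite union of bounded subsets of the sets $U(\mathbb C_v)$ [BG, §2.6]. On those subsets the inequalities hold with some constant. ∎

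### 3.2. Proof of Theorem 3

Fix an integer $R\ge1$. Let $P\in X(\mathbb Q)$ lie outside a suitable proper closed subset. At each $v$ choose a chart as in Lemma 5, and put
$$U_v=\max_i\big|\log|x_i(P)|_v\big|,\qquad\gamma_p=\Big\lceil\frac{U_p}{R\log p}\Big\rceil\log p,\qquad\gamma_\infty=\frac{U_\infty}R.$$
Since $U_p/\log p$ is an integer, $\gamma_v\le U_v$. Also put
$$B_p=\mathbf 1_{U_p>0}\log p+\frac{n+1}RU_p,\qquad B_\infty=\frac{n+1}RU_\infty.$$
By Lemma 5,
$$\sum_vU_v\le h_D(P)+O(1),\qquad\sum_vB_v\le N^{(1)}(D,P)+\frac{n+1}Rh_D(P)+O(1).\tag{6}$$

Let $y$ be the coordinate on $\mathbb P^1$. Let $Y\to X\times\mathbb P^1$ be a dominant morphism from a smooth projective variety on which the functions $x_iy^{-b}$ are morphisms to $\mathbb P^1$, for all charts and all integers $|b|\le R$. For any integers $|b_i|\le R$,
$$\eta\wedge\operatorname{dlog}y=\bigwedge_i\operatorname{dlog}(x_iy^{-b_i})\wedge\operatorname{dlog}y.$$
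So (5) gives, for the norm on $K_Y$,
$$\log\|\eta\wedge\operatorname{dlog}y\|_v\le\big|\log|y|_v\big|+\sum_i\big|\log|x_i|_v-b_i\log|y|_v\big|+c_v.\tag{7}$$

Consider a point over $P$ with $\log|y|_v=\pm\gamma_v$. Take $b_i$ to be $\log|x_i|_v/\log|y|_v$ rounded towards zero, or $b_i=0$ if $\gamma_v=0$. Then $|b_i|\le R$.

At $v=\infty$, each term of the sum in (7) is at most $U_\infty/R$. At $v=p$ with $U_p>0$, each term is a multiple of $\log p$ smaller than $\gamma_p$, hence at most $\gamma_p-\log p\le U_p/R$. Keeping the same $b_i$ when $\log|y|_v$ changes by a bounded amount, we obtain
$$\Big|\big|\log|y|_v\big|-\gamma_v\Big|\le c_v\quad\Longrightarrow\quad\log\|\eta\wedge\operatorname{dlog}y\|_v\le B_v+c'_v.\tag{8}$$

**Case (a).** Choose $Y$ birational to $X\times\mathbb P^1$, and put $k_0=\mathbb Q(\sqrt{13},\sqrt{17})$.

Every place of $\mathbb Q$ has an even number of extensions to $k_0$, all of the same local degree. Indeed, decomposition groups at unramified places are cyclic, and each of $13,17$ is a square modulo the other.

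Hence there is an idele $\xi$ of $k_0$ of norm one with $\log|\xi_w|_w=\gamma_v$ at half of the places $w\mid v$, and $\log|\xi_w|_w=-\gamma_v$ at the other half. The group of idele classes of norm one is compact. So some $y\in k_0^*$ satisfies the hypothesis of (8) at every place, with $c_v$ depending only on $k_0$. Moreover $h(y)\le h_D(P)+O(1)$.

Apply (4) to $\omega\wedge\operatorname{dlog}y$. By Lemma 5, (6) and (8),
$$h_{K_Y}(P,y)\ge h_{K_X+D}(P)-N^{(1)}(D,P)-\frac{n+1}Rh_D(P)-O(1).\tag{9}$$

Outside a proper closed subset $Z\subset X\times\mathbb P^1$, the map from $Y$ is an isomorphism, and (Can) bounds the left side of (9) by $\varepsilon(h_A(P)+h(y))+O(1)$. Over a dense open subset of $X$, the fibres of $Z$ have at most $e$ points, for some $e$. Replacing $y$ by $2^ty$ for a suitable $0\le t\le e$ avoids $Z$ and preserves all the estimates.

Since $h_D\le Ch_A+O(1)$, taking $R$ large and $\varepsilon$ small proves (Trunc).

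**Case (b).** Add a coordinate $z$ and put $u=(z+\sqrt2)/(z-\sqrt2)$, so that
$$\operatorname{dlog}u=-2\sqrt2\,\frac{\mathrm dz}{z^2-2}.$$
Choose $Y$ as above, with a birational morphism to $X\times\mathbb P^1\times\mathbb P^1$. Require in addition that all $x_iu^{-b}$ and $yu^{-b}$ with $|b|\le R$ become morphisms over $\mathbb Q(\sqrt2)$. This can be achieved over $\mathbb Q$ by resolving the corresponding maps to the Weil restriction of $\mathbb P^1$. Put
$$\Theta=\eta\wedge\operatorname{dlog}y\wedge\frac{\mathrm dz}{z^2-2}.$$

Take $y=\prod_pe^{\gamma_p}$, a positive integer, and let $H=\max(U_\infty,\log y)$. Then $H\le h_D(P)+O(1)$. Take $z=r/s$, where $r+s\sqrt2=(3+2\sqrt2)^m$. Then $u=(3+2\sqrt2)^{2m}$, and we choose $m\ge1$ so that
$$H/R\le\log u\le H/R+O(1).$$
Both $h(y)$ and $h(z)$ are at most $h_D(P)+O(1)$.

Since $r^2-2s^2=1$, (5) gives
$$\Big\|\frac{\mathrm dz}{z^2-2}\Big\|_p\le e^{c_p}\max(|r|_p,|s|_p)^2=e^{c_p}.$$
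With (8), this gives $\log\|\Theta\|_p\le B_p+c_p$.

At infinity, apply the argument for (7) to the $n+1$ functions $x_1,\dots,x_n,y$, with $u$ in the role of $y$. It gives $\log\|\Theta\|_\infty\le(n+2)H/R+O(1)$. Hence (9) holds at $(P,y,z)$, with $2n+3$ in place of $n+1$.

To avoid the exceptional set, first multiply $y$ by a bounded power of $2$, and then increase $m$ by a bounded amount. This succeeds for $P$ in a dense open set, because a nonzero polynomial of degree at most $e$ in each of two variables cannot vanish on an $(e+1)\times(e+1)$ grid. Conclude as in case (a). ∎

## 4. From truncation to all differential tensors

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$ and positive real numbers $h_j\to\infty$. The phrase "almost all $j$" and the symbol $\lim$ refer to $\mathcal U$.

Let $W$ be a smooth projective variety over $\mathbb Q$. Call a sequence $w_j\in W(\mathbb Q)$ *admissible* if its ample height is $O(h_j)$ and each proper closed subset is avoided by almost all $w_j$. If such a sequence exists, $W$ is geometrically integral. Admissible sequences lift to birational modifications and push forward under dominant maps, after discarding a set of indices not in $\mathcal U$.

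**Proposition 6.** *Assume (Trunc) over $\mathbb Q$ for all snc pairs $(V,B)$ with $V$ birational over $\mathbb Q$ to a projective space. Let $(w_j)$ be admissible on $W$, and let $s$ be a nonzero rational section of $\Omega_W^{\otimes m}$. Then*
$$\lim\frac1{h_j}\sum_v\log\|s(w_j)\|_v\ge0.$$

We use three published results. On a complex projective manifold, a real numerical curve class $\alpha$ is *movable* if it is nonnegative on effective divisors. It defines slopes $\mu=(c_1\cdot\alpha)/\operatorname{rank}$.

- **Slopes** ([GKP]; see also [CP, §2]). For any movable class, torsion-free sheaves have unique Harder–Narasimhan filtrations. Both $\mu_{\max}$ and $\mu_{\min}$ are additive under reflexive tensor products.
- **Algebraicity** ([CP, Theorem 1.1]). A foliation $\mathcal F$ with $\mu_{\min}(\mathcal F)>0$ for some movable class is algebraic. That is, it is generically the relative tangent sheaf of a dominant rational map.
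- **Toroidalization** ([ADK, Theorem 1.1]). Consider a dominant morphism of projective varieties over a field of characteristic zero. After projective birational modifications of source and target, it becomes a toroidal morphism $f:(W',B')\to(V,B)$ of smooth varieties with snc divisors. In particular $f^{-1}(B)\subset B'$, and formally locally $f$ is monomial in coordinates adapted to $B'$ and $B$.

*Proof of Proposition 6.*

**Step 1: a movable class.** For a line bundle $M$ on $W_{\overline{\mathbb Q}}$, put
$$\alpha(M)=\lim h_M(w_j)/h_j.$$
This is finite and additive, and it is nonnegative on ample bundles and on effective divisors. If $M$ is numerically trivial and $H$ is ample, then $H+tM$ is ample for every $t\in\mathbb Z$, so $\alpha(M)=0$.

Numerical classes, and those among them that contain effective divisors, are the same over $\overline{\mathbb Q}$ and over $\mathbb C$. So $\alpha$ is a movable class on $W_{\mathbb C}$. It is invariant under $\operatorname{Aut}(\mathbb C)$ because the $w_j$ are rational.

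We claim that
$$\mu_{\max}(\Omega_W)\le0.\tag{10}$$

**Step 2: a fibration.** Suppose (10) fails. Let $\mathcal F\subset T_{W_{\mathbb C}}$ be the term of the Harder–Narasimhan filtration that collects the positive slopes; it may be zero. By uniqueness it is invariant under $\operatorname{Aut}(\mathbb C)$, so it is defined over $\mathbb Q$.

All slopes of $\mathcal Q=T_W/\mathcal F$ are nonpositive, and at least one is negative. Put $r=\operatorname{rank}\mathcal Q\ge1$ and $M_0=(\det\mathcal Q)^\vee$. Then $M_0$ is an invertible subsheaf of $\Omega_W^r$, and
$$\alpha(M_0)>0.\tag{11}$$

If $\mathcal F\ne0$, the $\mathcal O$-linear map $\mathcal F\otimes\mathcal F\to\mathcal Q$ induced by the Lie bracket vanishes, since $2\mu_{\min}(\mathcal F)>0\ge\mu_{\max}(\mathcal Q)$. So $\mathcal F$ is a foliation, and it is algebraic. Hence there are $r$ algebraically independent functions in $\mathbb C(W)$ killed by $\mathcal F$. This is also true if $\mathcal F=0$.

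These functions can be taken in $\mathbb Q(W)$. First specialize their coefficients to $\overline{\mathbb Q}$, keeping the wedge of their differentials nonzero. The elementary symmetric functions of the Galois conjugates of each function are killed by $\mathcal F$. Together they generate a field of transcendence degree at least $r$, so we may choose $r$ independent ones.

We obtain a dominant map $(f_1,\dots,f_r):W\dashrightarrow\mathbb P^r$ over $\mathbb Q$. The generic fibre of $M_0$ is spanned by $\mathrm df_1\wedge\dots\wedge\mathrm df_r$.

**Step 3: applying (Trunc).** Resolve this map and toroidalize it. We get a birational morphism $\rho:W'\to W$ and a toroidal morphism $f:(W',B')\to(V,B)$, with $V$ birational to $\mathbb P^r$.

In monomial coordinates, the map $f^*\Omega_V(\log B)\to\Omega_{W'}(\log B')$ is given by a constant matrix. This matrix has rank $r$ because $f$ is dominant. So the image is a subbundle, and $M_1=f^*(K_V+B)$ is a line subbundle of $\Omega^r_{W'}(\log B')$. The map
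$$\rho^*M_0\to\Omega^r_{W'}\subset\Omega^r_{W'}(\log B')$$
factors through $M_1$, because it does so generically.

Let $E=(f^*B)_{\rm red}$, and let $E_0$ be a component of $E$. The residue along $E_0$ is nonzero on $f^*\Omega_V(\log B)$: if $b$ is a local equation of $B$, then $\operatorname{dlog}f^*b$ has residue $\operatorname{ord}_{E_0}f^*b>0$. The residue on $r$-forms is contraction with this linear form. Hence a local generator of $M_1$ has nonzero residue along $E_0$.

Regular forms have residue zero. So the nonzero map $\rho^*M_0\to M_1$ vanishes along $E$. If $w'_j$ is the lift of $w_j$, then for almost all $j$,
$$h_{M_0}(w_j)\le h_{K_V+B}(f(w'_j))-h_E(w'_j)+O(1).$$
Since $E$ and $f^*B$ have the same support,
$$h_E(w'_j)\ge N^{(1)}(E,w'_j)-O(1)\ge N^{(1)}(B,f(w'_j))-O(1).$$
The sequence $f(w'_j)$ is admissible. So (Trunc) for $(V,B)$ gives $\alpha(M_0)\le0$. This contradicts (11) and proves (10).

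**Step 4: tensors.** Choose a smooth projective modification $\pi:\widetilde W\to W$ on which $s$ spans a line subbundle $M$ of $\pi^*\Omega_W^{\otimes m}$. Let $\widetilde\alpha$ be the class of the lifted sequence. By (4), the limit in the proposition equals $-\widetilde\alpha(M)$.

The sheaf $M$ injects into $\Omega_{\widetilde W}^{\otimes m}$. Applying (10) to $\widetilde W$ gives $\widetilde\alpha(M)\le m\,\mu_{\max}(\Omega_{\widetilde W})\le0$. ∎

## 5. From rational points to algebraic points

We encode an algebraic point by a bounded number of rational numbers, among them the multiplication table of its ring of integers. A sequence of algebraic points then becomes a sequence of rational points on an auxiliary variety $W$. Differentiating the multiplication table on $W$ produces the discriminant term.

### 5.1. Moderate elements

Let $L_j$ be number fields of a fixed degree $d$, with $\log|\operatorname{disc}L_j|=O(h_j)$. Form the ultraproducts
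$${}^*\mathbb Q=\mathbb Q^{\mathbb N}/\mathcal U\ \subset\ {}^*L=\Big(\prod_jL_j\Big)/\mathcal U.$$
These are fields. Call $f\in{}^*L$ *moderate* if it has a representative $(f_j)$ with $h(f_j)=O(h_j)$. The moderate elements form a subfield. The coordinates of a moderate element in a moderate basis are moderate, by Cramer's rule applied to conjugates.

**Lemma 7.**

1. *Let $\mathfrak a_j$ be nonzero fractional ideals of $L_j$ whose numerators and denominators have logarithmic norm $O(h_j)$. Then they have $\mathbb Z$-bases whose $d$ members define moderate elements.*
2. *There is a moderate $\theta$ such that the images of $\theta_j$ under the $d$ complex embeddings have absolute value at most $d+1$ and mutual distances at least $1/2$. In particular $L_j=\mathbb Q(\theta_j)$.*

*Proof.* (1) Multiplying by the norm of the denominator, we may assume $\mathfrak a_j$ integral. Use the maximum norm on $L_j\otimes\mathbb R$. Every nonzero algebraic integer has norm at least $1$ in this sense. By Minkowski's second theorem, all successive minima of $\mathfrak a_j$ are therefore $\ll_d\mathrm N\mathfrak a_j\,|\operatorname{disc}L_j|^{1/2}$. Some basis satisfies a bound of the same form.

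(2) By the proof of (1), there are positive integers $m_j=e^{O(h_j)}$ such that every point of $L_j\otimes\mathbb R$ is within $1/4$ of $m_j^{-1}\mathcal O_{L_j}$. Take $\theta_j$ in this lattice within $1/4$ of the point with real coordinates $1,2,\dots$ and complex coordinates $\sqrt{-1},2\sqrt{-1},\dots$. ∎

Fix such a $\theta$. Let $F$ be its minimal polynomial over ${}^*\mathbb Q$, which is represented by the minimal polynomials of the $\theta_j$. Let $\Psi$ be a finite set of moderate elements of ${}^*\mathbb Q$ containing the coefficients of $F$. Put
$$\mathcal K=\mathbb Q(\Psi),\qquad\mathcal L=\mathcal K(\theta).$$
Then $[\mathcal L:\mathcal K]=d$. Any finite set of moderate elements lies in $\mathcal L$ once we add to $\Psi$ their coordinates in the basis $1,\theta,\dots,\theta^{d-1}$. We do this for all the moderate elements introduced below.

Choose a smooth projective model $W$ of $\mathcal K$ on which every $\psi\in\Psi$ is a morphism to $\mathbb P^1$. Representatives of the coordinates on an affine open subset give points $w_j\in W(\mathbb Q)$ for almost all $j$. For each $f\in\mathcal K$ we have $f(w_j)=f_j$ for almost all $j$. The sequence $(w_j)$ is admissible, because $\mathcal K$ is a field of moderate elements.

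All differentials are taken over $\mathbb Q$. Since $\Omega^r_{\mathcal L}=\Omega^r_{\mathcal K}\otimes_{\mathcal K}\mathcal L$, a form $\beta\in\Omega^r_{\mathcal L}$ is uniquely $\sum_{i<d}\theta^i\beta_i$ with $\beta_i\in\Omega^r_{\mathcal K}$. For almost all $j$ it has a specialization
$$\beta(j)=\sum_i\theta_j^i\,\beta_i(w_j)\in\Omega^r_W(w_j)\otimes_{\mathbb Q}L_j.$$
Any finite collection of identities involving sums, wedge products and multiplication by elements of $\mathcal L$ survives specialization for almost all $j$.

An embedding $\sigma:L_j\to\mathbb C_v$ and the metric on $\Omega_W$ give a norm $\|\beta(j)\|_\sigma$. We often omit $j$. Thus $\mathrm df$ always means the specialization of the form $\mathrm df\in\Omega_{\mathcal L}$.

### 5.2. The local estimate

Let $\mathfrak d$ be the different of $L_j/\mathbb Q$. If $\sigma:L_j\to\mathbb C_p$ induces the prime $\mathfrak p$, with ramification index $e_{\mathfrak p}$, put
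$$\kappa_\sigma=\frac{\log p}{e_{\mathfrak p}},\qquad\delta_\sigma=\kappa_\sigma\operatorname{ord}_{\mathfrak p}\mathfrak d.$$
At infinity put $\kappa_\sigma=\delta_\sigma=0$. Then
$$\frac1d\sum_{\sigma\text{ inducing }\mathfrak p}\kappa_\sigma=q_{\mathfrak p},\qquad\frac1d\sum_{v,\sigma}\delta_\sigma=\frac1d\log|\operatorname{disc}L_j|.\tag{12}$$

**Proposition 8.** *Let $\Phi$ be a finite set of nonzero moderate elements, and let $n,R\ge1$ be integers. For every sufficiently large $\Psi$, the following holds for almost all $j$. For all $x_1,\dots,x_n\in\Phi$, all $v$ and all $\sigma:L_j\to\mathbb C_v$,*
$$\log\|\operatorname{dlog}x_1\wedge\dots\wedge\operatorname{dlog}x_n\|_\sigma\le\delta_\sigma+\kappa_\sigma+\frac1R\sum_i\big|\log|x_i|_\sigma\big|+c_v.$$
*The term $\kappa_\sigma$ may be omitted if all $|x_i|_\sigma=1$. The constants $c_v$ do not depend on $j$.*

Here "sufficiently large" means containing a certain finite set, which is constructed before $W$ is chosen. The proof uses only finitely many identities between forms, so one set of indices $j$ serves for all places.

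*Proof.* **Auxiliary elements for the finite places.** For each $j$, let $\mathfrak r$ be the product of the primes at which some $x\in\Phi$ is not a unit. For $x\in\Phi$, let $\mathfrak s_x$ be the fractional ideal whose order at each $\mathfrak p$ is $(\operatorname{ord}_{\mathfrak p}x)/R$ rounded towards zero. Lemma 7 gives moderate bases $(\tau_a)$ of $\mathfrak r$, $(s_{x,a})$ of $\mathfrak s_x$, and $(e_a)$ of $\mathcal O_{L_j}$. Define three finite sets of moderate elements.

- $\Phi_1$ consists of the elements of $\Phi$, the $\tau_a$, the $s_{x,a}^{\pm1}$, and all $xs_{x,a}^{-R}\tau_b^{-m}$ with $x\in\Phi$ and $|m|<R$.
- For each $f\in\Phi_1$, choose a moderate basis of the denominator ideal of $f$. The set $\Phi_2$ consists of all $t$ and $tf$ with $t$ in this basis. Its members are sequences of algebraic integers.
- $\Psi_0$ consists of the coordinates of the members of $\Phi_2$ in the basis $(e_a)$, and the structure constants $\gamma_{abc}$ defined by $e_ae_b=\sum_c\gamma_{abc}e_c$. Its members are sequences of rational integers.

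We require $\Psi\supset\Psi_0$.

**The different.** Fix $j$, and fix $\sigma$ inducing $\mathfrak p\mid p$. Let $\mathcal O$ be the localization of $\mathcal O_{L_j}$ at $\mathfrak p$, and put $\mathcal V=\Omega_W(w_j)\otimes L_j$. Define submodules of $\mathcal V$ by
$$\Lambda=\sum_{\psi\in\Psi_0}\mathcal O\,\mathrm d\psi,\qquad\Lambda^+=\Lambda+\sum_a\mathcal O\,\mathrm de_a.$$
By (5) and the ultrametric inequality, every element of $\Lambda$ has norm at most $e^{c_p}$.

Differentiating the multiplication table gives
$$e_a\,\mathrm de_b+e_b\,\mathrm de_a\equiv\sum_c\gamma_{abc}\,\mathrm de_c\pmod\Lambda.$$
Therefore the $\mathbb Z$-linear map $\mathcal O_{L_j}\to\mathcal V/\Lambda$ sending $e_a$ to $\mathrm de_a$ is a derivation. The module $\Omega_{\mathcal O_{L_j}/\mathbb Z}$ is cyclic with annihilator $\mathfrak d$ [S, Chapter III, §7]. Hence $\Lambda^+=\Lambda+\mathcal O\xi$ for some $\xi$ with $\mathfrak d\xi\subset\Lambda$. Since $\xi\wedge\xi=0$,
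$$\log\|\beta_1\wedge\dots\wedge\beta_n\|_\sigma\le\delta_\sigma+c_p\qquad\text{for all }\beta_1,\dots,\beta_n\in\Lambda^+.\tag{13}$$

For $g\in\Phi_2$, differentiating its expansion in the basis $(e_a)$ shows that $\mathrm dg\in\Lambda^+$. If $f\in\Phi_1$ is integral at $\mathfrak p$, some basis element $t$ of its denominator ideal is a unit at $\mathfrak p$. Then
$$\mathrm df=t^{-1}\big(\mathrm d(tf)-f\,\mathrm dt\big)\in\Lambda^+.\tag{14}$$
If all the $x_i$ are units at $\mathfrak p$, then (13) and (14) give the required bound without $\kappa_\sigma$.

**Truncation.** Otherwise $\mathfrak p$ divides $\mathfrak r$ exactly once, so some $\tau=\tau_a$ is a uniformizer at $\mathfrak p$. For each $i$, some $s_i=s_{x_i,b}$ generates $\mathfrak s_{x_i}$ at $\mathfrak p$. Thus
$$x_i=\tau^{m_i}s_i^Ru_i,$$
where $|m_i|<R$ and $u_i\in\Phi_1$ is a unit at $\mathfrak p$.

Choose $s'_i\in\{s_i,s_i^{-1}\}$ integral at $\mathfrak p$. By (14),
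$$s'_i\operatorname{dlog}x_i=m_is'_i\frac{\mathrm d\tau}\tau\pm R\,\mathrm ds'_i+s'_i\frac{\mathrm du_i}{u_i}\ \in\ \Lambda^++\mathcal O\frac{\mathrm d\tau}\tau.$$
We have $\mathrm d\tau\in\Lambda^+$ and $\mathrm d\tau\wedge\mathrm d\tau=0$. So
$$\tau s'_1\cdots s'_n\,\operatorname{dlog}x_1\wedge\dots\wedge\operatorname{dlog}x_n$$
is a sum of wedge products of elements of $\Lambda^+$. Now apply (13), together with
$$-\log|\tau|_\sigma=\kappa_\sigma,\qquad-\log|s'_i|_\sigma\le\frac1R\big|\log|x_i|_\sigma\big|.$$

**The infinite place.** Number the $d$ complex embeddings of each $L_j$. For each $x\in\Phi$ and each of these $d$ sequences of embeddings $\sigma$, proceed as follows.

Choose an integral power $s$ of $2$ such that $u=xs^{-R}$ satisfies $1\le|u|_\sigma<2^R$. Both $s$ and $u$ are moderate. Some integer $a\in\{0,\dots,d\}$ is at distance at least $1/2$ from all conjugates of $u_j$, and a single $a$ works for almost all $j$.

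All conjugates of $g=1/(u-a)$ have absolute value at most $2$. Write $g=\sum_{i<d}t_i\theta^i$ with $t_i\in{}^*\mathbb Q$. By Lemma 7(2) and the Vandermonde formula, the rational numbers $(t_i)_j$ are bounded in absolute value. We require that $\Psi$ contain $s$ and the $t_i$.

The coefficients of $F$ are bounded in absolute value, so by (5) their differentials have bounded norm. Also $|F'(\theta)|_\sigma\ge2^{1-d}$. Differentiating $F(\theta)=0$ gives $\|\mathrm d\theta\|_\sigma=O(1)$. Consequently $\|\mathrm dg\|_\sigma=O(1)$, and
$$\|\operatorname{dlog}u\|_\sigma=\frac{|u-a|_\sigma^2}{|u|_\sigma}\|\mathrm dg\|_\sigma=O(1).$$
Since $\operatorname{dlog}x=R\operatorname{dlog}s+\operatorname{dlog}u$, applying (5) to $s$ yields
$$\log\|\operatorname{dlog}x\|_\sigma\le\frac1R\big|\log|x|_\sigma\big|+O(1).$$
Taking wedge products finishes the proof. ∎

### 5.3. Proof of Theorem 4

The implications $4\Rightarrow3\Rightarrow2\Rightarrow1$ are immediate. Assume statement 1.

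Let $Y$ be a smooth projective variety birational over $\mathbb Q$ to $\mathbb P^m$. By Hironaka's theorem there is a birational morphism $\pi:Y'\to Y$, where $Y'$ is obtained from $\mathbb P^m$ by blowups along smooth centres. The divisor $K_{Y'}-\pi^*K_Y$ is effective, so (Can) for $Y'$ implies (Can) for $Y$. By Theorem 3(b), the hypothesis of Proposition 6 holds.

**A sequence of counterexamples.** Suppose (Gen) fails for some $(X,D)$ over $k$, some degree bound and some $\varepsilon>0$. Regard $X$ as a smooth projective integral $\mathbb Q$-scheme of dimension $n\geq 1$. This does not change $K_X$, absolute heights or counting functions. Normalize $h_A\ge1$.

Enumerate the countably many proper closed subsets of $X$. Choose closed points $P_j\notin D$ of bounded degree, with $P_j$ outside the first $j$ of these subsets, such that
$$h_{K_X+D}(P_j)>N^{(1)}(D,P_j)+\Delta(P_j)+\varepsilon h_A(P_j)+j.\tag{15}$$
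After passing to a subsequence, their residue fields $L_j$ have a fixed degree $d$ over $\mathbb Q$.

Put $h_j=h_A(P_j)$. Since $h_{K_X+D}=O(h_A)$, (15) shows that $h_j\to\infty$ and $\log|\operatorname{disc}L_j|=O(h_j)$. So §5.1 applies. The map $f\mapsto(f(P_j))$ embeds the function field $k(X)$ in the field of moderate elements.

Fix $\omega$ and the charts of Lemma 5, and let $\Phi$ be the set of all chart functions. Choose $R$ so large that $\frac nRh_D\le\frac\varepsilon2h_A+O(1)$. Choose $\Psi$ as in Proposition 8, and large enough that $k(X)\subset\mathcal L$. We are in characteristic zero, so the image of $\omega$ in $\Omega^n_{\mathcal L}$ is nonzero.

**The form $\omega$ is small on $W$.** For each $\sigma:L_j\to\mathbb C_v$, apply Lemma 5 to the corresponding point of $X(\mathbb C_v)$. Then apply Proposition 8 to the resulting chart. For almost all $j$ we get
$$\log\|\omega(j)\|_\sigma\le\log\|\omega(P_j)\|_\sigma^{\log}+\delta_\sigma+\mathbf 1_{\lambda_\sigma(P_j)>0}\,\kappa_\sigma+\frac nR\lambda_\sigma(P_j)+c_v.$$
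To justify the indicator, note that outside a fixed finite set of primes, $\lambda_\sigma(P_j)=0$ forces the chart functions to be units. At the remaining primes, $\kappa_\sigma\le\log p$ is absorbed in $c_p$.

Sum over $v$ and $\sigma$, using (4), (12) and (15):
$$\begin{aligned}\frac1d\sum_{v,\sigma}\log\|\omega(j)\|_\sigma&\le-h_{K_X+D}(P_j)+\Delta(P_j)+N^{(1)}(D,P_j)+\frac nRh_D(P_j)+O(1)\\&\le-\frac\varepsilon2h_j+O(1).\end{aligned}\tag{16}$$

**Descent to $W$.** Let $\omega_1,\dots,\omega_d$ be the images of $\omega$ under the $d$ embeddings of $\mathcal L$ in an algebraic closure of $\mathcal K$. Put
$$s=\sum_{\pi\in\mathfrak S_d}\omega_{\pi(1)}\otimes\dots\otimes\omega_{\pi(d)}.$$
This tensor is Galois invariant, so it lies in $(\Omega^n_{\mathcal K})^{\otimes d}\subset\Omega_{\mathcal K}^{\otimes nd}$. It is nonzero, because its image in the symmetric algebra of $\Omega^n_{\mathcal K}\otimes\overline{\mathcal K}$ is $d!\,\omega_1\cdots\omega_d$.

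The formula for $s$ is symmetric in the roots of $F$, so it commutes with specialization. Thus for almost all $j$, the value $s(w_j)$ is the symmetrized tensor product of the $d$ conjugates of $\omega(j)$. Therefore
$$\log\|s(w_j)\|_v\le\sum_{\sigma:L_j\to\mathbb C_v}\log\|\omega(j)\|_\sigma+c_v.$$
By (16),
$$\lim\frac1{h_j}\sum_v\log\|s(w_j)\|_v\le-\frac{d\varepsilon}2<0.$$
This contradicts Proposition 6. Hence (Gen) holds. ∎
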